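\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\Bbbk}
\newcommand{\E}{\mathsf{E}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\com}{\check{\omega}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\setcounter{tocdepth}{1}

\title{Rigidity of naive categorifications in infinite type}
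\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a symmetrizable Kac-Moody algebra of affine or indefinite type. For all but finitely many highest weights, we show that every naive categorification of a simple integrable module is given by cyclotomic quiver Hecke algebras. Here ``naive'' means that only adjunctions, commutator isomorphisms and divided squares are assumed, and no natural transformations are specified. We deduce this from a rigidity theorem for 2-categories in which the quiver Hecke relations hold exactly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

There are two ways to say that a Kac-Moody algebra $\g$ acts on categories. The naive way asks for biadjoint functors $\E_i,\F_i$ and for unspecified isomorphisms lifting the commutation relations of $U_q(\g)$. The strong way, due to Chuang-Rouquier \cite{CR,R} and Khovanov-Lauda \cite{KL1,KL3}, also asks for natural transformations obeying the relations of a quiver Hecke algebra. The structure theory is built on the strong notion. For instance, the uniqueness theorems for categorifications of simple modules \cite{CR,R} and of tensor products \cite{LW} compare categories on which a quiver Hecke algebra already acts.

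Cautis \cite{Ca} proposed that the two notions should be nearly the same. He works in simply laced type and adds to a naive action a family $\theta$ of central elements of degree two. From these he derives the quiver Hecke relations modulo certain ``transient'' maps, which he eliminates for $\mathfrak{sl}_n$. This leaves open whether the quiver Hecke algebra is forced by the relations of $U_q(\g)$ alone. We prove that it is, in infinite type and away from finitely many highest weights.

\subsection{Main results}

Throughout, $\g$ has an indecomposable symmetrizable Cartan matrix of affine or indefinite type. The ground field $\kk$ is uncountable and algebraically closed, of any characteristic.

A \emph{naive categorification} of the simple integrable module $V(\La)$ is a naive action on graded additive categories which is generated by a highest weight object with endomorphism ring $\kk$ (see section \ref{sec:def}). We assume nothing about natural transformations or about the centres of the categories.

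\begin{Theorem}\label{thm:unique}
There is a constant $N$, depending only on the Cartan matrix, with the following property. Let $\La$ be a dominant weight with $\sum_i \La_i \ge N$. Then every naive categorification of $V(\La)$ is equivalent, compatibly with the functors $\E_i$ and $\F_i$, to the category of graded projective modules over the cyclotomic quiver Hecke algebras $R^\La_Q(\beta)$, for some parameters $Q$.
\end{Theorem}

These module categories are naive categorifications by \cite{KK,Kas}, so the theorem lists all of them. In particular, higher divided powers, Serre isomorphisms and the action of the Khovanov-Lauda-Rouquier 2-category come for free.

We deduce Theorem \ref{thm:unique} from a statement about 2-categories. The terms in it are defined in section \ref{sec:naive}.

\begin{Theorem}\label{thm:main}
Let $\La$ be as above and let $\K$ be a naive action of type $\La$.
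\begin{enumerate}
\item[(a)] $\K$ carries a twisted quiver Hecke action. In particular, for every weight $\nu$, a quiver Hecke algebra with parameters in $\End(\one_\nu)$ acts on the products $\one_\nu \E_{j_1} \cdots \E_{j_n}$.
\item[(b)] If the Cartan matrix is symmetric and $\K$ has $\theta$-classes, the action can be chosen untwisted. It is then an ordinary quiver Hecke action, whose parameters have coefficients in the centre of $\K$.
\end{enumerate}
\end{Theorem}

No transient maps are divided out. Cautis expected that they could be avoided when the Dynkin diagram is a tree \cite[\S 12]{Ca}, and we confirm this in our range.

\begin{Corollary}\label{cor:tree}
In Theorem \ref{thm:main}(b), suppose that the Dynkin diagram is a simply laced tree. Then $\K$ is a 2-representation of the Khovanov-Lauda 2-category $\dot{\mathcal U}_Q(\g)$.
\end{Corollary}

\begin{Remark}
We do not treat finite type. We also do not treat the finitely many values of $(\La_i)$ with $\sum_i\La_i<N$, which include the basic representations. Our proof moves upwards from weights whose coordinates are all large, and in those cases it cannot reach every weight.
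\end{Remark}

\subsection{Earlier work}

The case of $\mathfrak{sl}_2$, in the presence of a geometric deformation, is due to Cautis, Kamnitzer and Licata \cite{CKL1}. From \cite{Ca} we take the idea of finding crossings in one-dimensional spaces of morphisms, and the method of fixing their scalars by commuting them with dots. The rank argument in Lemma \ref{lem:gen}(b) comes from \cite[Lemma 3.6]{CL} and \cite[\S 13]{Ca}. Lemma \ref{lem:desc} is a form of faithfully flat descent. The new ingredients are the compression map of section \ref{sec:step0}, the twisted actions which take the place of $\theta$, and the method of Lemma \ref{lem:est}.

We use no result of \cite{Ca}. Section \ref{sec:fold} shows that the existence of divided squares, which we assume, does not follow from the axioms in \cite[\S 2.2]{Ca}.

\section{Naive actions}\label{sec:naive}

\subsection{Notation}

Let $(a_{ij})_{i,j\in I}$ be the Cartan matrix and write $(\al_i,\al_j)=d_ia_{ij}$ for the invariant form. The \emph{coordinates} of a weight $\la$ are the integers $\la_i=(\la,\al_i)/d_i$. Put $q_i=q^{d_i}$ and let $[n]_i$ be the balanced quantum integer in $q_i$. We write $\la\le\mu$ if $\mu-\la$ is a sum of simple roots, and call an interval $[\la,\mu]$ a \emph{box}. The set of weights of $V(\La)$ is $S(\La)$.

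Our 2-categories are graded, additive, $\kk$-linear and idempotent complete, and their interchange law has no signs. We write $\Hom^d(A,B)$ for the 2-morphisms $A\to B\langle d\rangle$, and $\Hom(A,B)$ for the sum over all $d$. Put $Z_\la=\End(\one_\la)$ and $z_\la=\dim_q Z_\la$. Identity 2-morphisms are denoted like the corresponding 1-morphisms, and are often omitted.

\subsection{Definition of naive actions}\label{sec:def}

A \emph{naive action} is a 2-category $\K$ whose objects are indexed by weights, with 1-morphisms $\E_i\one_\la:\la\to\la+\al_i$ and $\F_i\one_\la:\la\to\la-\al_i$, such that:
\begin{enumerate}
\item[(i)] the right and left adjoints of $\E_i\one_\la$ are $\one_\la\F_i\langle d_i(\la_i+1)\rangle$ and $\one_\la\F_i\langle -d_i(\la_i+1)\rangle$;
\item[(ii)] $\E_i\F_i\one_\la\cong\F_i\E_i\one_\la\oplus\bigoplus_{[\la_i]_i}\one_\la$ if $\la_i\ge0$, and $\F_i\E_i\one_\la\cong\E_i\F_i\one_\la\oplus\bigoplus_{[-\la_i]_i}\one_\la$ if $\la_i\le0$;
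\item[(iii)] $\E_j\F_i\one_\la\cong\F_i\E_j\one_\la$ if $i\ne j$;
\item[(iv)] each $\E_i\E_i\one_\la$ is isomorphic to $G\langle d_i\rangle\oplus G\langle -d_i\rangle$ for some $G$.
\end{enumerate}
It has \emph{type $\La$} if the spaces $\Hom^d$ are finite dimensional, $z_\la\in 1+q\mathbb N[[q]]$ for $\la\in S(\La)$, and $\one_\la=0$ for all other $\la$.

A \emph{word} is a composite of $\E$'s and $\F$'s, and an \emph{$\E$-word} is one without $\F$'s. An \emph{edge} of colour $j$ is a one-letter word $e=\one_\nu\E_j\one_\la$, with source $\la$ and target $\nu$. Letters are numbered from the left.

A \emph{naive categorification of $V(\La)$} is a naive action by graded functors on graded, additive, idempotent complete categories $\cA_\la$, together with an object $L\in\cA_\La$. We require that $\E_iL=0$ for all $i$, that $\End(L)=\kk$, and that every object is a summand of a finite sum of shifts of objects $WL$ with $W$ a word. Let $\K_\cA$ be the 2-category generated by these functors, with all natural transformations as 2-morphisms. It has type $\La$ by Lemma \ref{lem:pos}.

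In type $\La$, Lemma \ref{lem:est} gives two facts that we use constantly. For a nonzero edge $e$ we have $\End^{<0}(e)=0$ and $\End^0(e)=\kk$. Also, $\Hom(\E_i\E_j\one_\la,\E_j\E_i\one_\la)$ vanishes below degree $-(\al_i,\al_j)$ and has dimension at most one in that degree. Elements of that degree are called \emph{crossings}.

Suppose the Cartan matrix is symmetric, with $d_i=1$. We say that $\K$ \emph{has $\theta$-classes} if each $Z^2_\nu$ contains elements $\theta_i$, $i\in I$, with the following property. For every nonzero crossing $T\in\End(\E_j\one_\nu\E_j)$, the composite $T(\E_j\theta_i\E_j)T$ is nonzero exactly when $i=j$. So the classes are indexed by fundamental weights, like the deformations in \cite{CKL2}. When the Cartan matrix is invertible over $\kk$, they can be formed from the classes of \cite[\S 13]{Ca}.

\subsection{Quiver Hecke algebras}\label{sec:klr}

\emph{Parameters} over a graded commutative ring $Z$ are polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ over $Z$, with $Q_{ii}=0$. For $i\neq j$ we require that $Q_{ij}$ is homogeneous of degree $-2(\al_i,\al_j)$, where $\deg u=2d_i$ and $\deg v=2d_j$, and that the coefficient of $u^{-a_{ij}}$ is invertible.

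The algebra $R_Q(\beta)$ is generated by idempotents indexed by sequences of colours, commuting dots $x_r$ and crossings $T_r$. The crossing $T_r$ commutes with $x_s$ for $s\neq r,r+1$ and with $T_s$ for $|r-s|>1$. On a sequence with colours $i,j,k$ in positions $r,r+1,r+2$ we have
\begin{gather}
T_rx_r-x_{r+1}T_r=x_rT_r-T_rx_{r+1}=\delta_{ij},\tag{K1}\\
T_rT_r=Q_{ij}(x_r,x_{r+1}),\tag{K2}\\
T_rT_{r+1}T_r-T_{r+1}T_rT_{r+1}=\delta_{ik}\,\frac{Q_{ij}(x_r,x_{r+1})-Q_{ij}(x_{r+2},x_{r+1})}{x_r-x_{r+2}}.\tag{K3}
\end{gather}
For $Z=\kk$, the cyclotomic quotient $R^\La_Q(\beta)$ is defined by setting $x_1^{\La_i}=0$ on sequences beginning with $i$. We quote two results.

\begin{itemize}
\item[(F1)] \cite{KK,Kas,Br} With suitable shifts, induction and restriction make the categories of finitely generated graded projective $R^\La_Q(\beta)$-modules a naive categorification of $V(\La)$ and a 2-representation of the Khovanov-Lauda 2-category. Induction is exact on all modules. Over $\mathbb Q(q)$, the Grothendieck groups of projective and of finite dimensional modules are both $V(\La)$.
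\item[(F2)] \cite[\S 3]{KL3} The Khovanov-Lauda 2-category satisfies (i)--(iii) and has finite dimensional spaces $\Hom^d$. Its 2-morphisms between $\E$-words are spanned by elements of the quiver Hecke algebra multiplied by monomials in bubbles of positive degree.
\end{itemize}

\subsection{Twisted actions}

Let $\cB$ be a box, or the set of all weights. The data of a \emph{twisted quiver Hecke action} on $\cB$ are:
\begin{itemize}
\item a crossing $T_{ij}:\E_i\E_j\one_\la\to\E_j\E_i\one_\la$ for each two-letter $\E$-word in $\cB$;
\item elements $y_e\in\End^{2d_j}(e)$ and $\om^k_e\in\End^{2d_k}(e)$, $k\in I$, for each edge $e$ in $\cB$, where $j$ is the colour of $e$;
\item parameters $Q^\nu$ over $Z_\nu$ for each $\nu\in\cB$.
\end{itemize}
On an $\E$-word $A=e_1\cdots e_n$ with colours $j_1,\dots,j_n$ put
$$\om^k_A=\om^k_{e_1}+\dots+\om^k_{e_n},\qquad x_r=y_{e_r}+\om^{j_r}_{e_1\cdots e_{r-1}},$$
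and let $T_r$ be the crossing of the letters $r$ and $r+1$. We require:
\begin{enumerate}
\item[(T1)] on each edge $e$, the elements $y_e$ and $\om_e^k$ ($k \in I$) commute with each other;
\item[(T2)] $T_{ij}\,\om^k_{\E_i\E_j}=\om^k_{\E_j\E_i}T_{ij}$;
\item[(T3)] $Q^\la_{jk}(u,v)=Q^\nu_{jk}(u+\om^j_e,v+\om^k_e)$ on each edge $e$ from $\la$ to $\nu$;
\item[(T4)] (K1)--(K3) hold, with parameters $Q^\nu$, on words of at most three letters with target $\nu$.
\end{enumerate}
Relations (K1)--(K3) are invariant under translating all dots of colour $k$ by a common central element and translating $Q$ accordingly. So (T1)--(T4) give an action of $R_{Q^\nu}(\beta)$ on $\E$-words of any length with target $\nu$.

The action is \emph{untwisted} if all $\om^k_e$ vanish. In that case (T3) says that the coefficients of $Q$ slide across every edge, that is, they lie in the centre of $\K$.

\subsection{Outline of proof}

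The estimates on spaces of morphisms are independent of everything else and are proved in the appendix. Until the end of Step \#4, $\K$ is a naive action of type $\La$ and $S=S(\La)$.
\begin{itemize}
\item Step \#0. When $\nu_i$ is large, $\F_i\one_\nu$ behaves in low degrees like adjoining a polynomial variable. We use this to move 2-morphisms in the direction $\al_i$.
\item Step \#1. Construct a twisted action near a weight whose coordinates are all large.
\item Step \#2. Extend a twisted action from a box to one more layer.
\item Step \#3. Show that in infinite type such layers exhaust $S$.
\item Step \#4. Remove the twist using $\theta$-classes.
\end{itemize}

\section{Step \#0 -- Large weights}\label{sec:step0}

Call an $\E$-word \emph{short} if it has at most four letters, and call a degree \emph{small} if it is at most $20\max|(\al_j,\al_k)|$. The letter $C$ denotes constants depending only on the Cartan matrix. We say that $\nu_i$ is \emph{large} if it exceeds such a constant, chosen so that the lemmas below hold at all weights within a bounded distance of $\nu$.

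In this section $\nu\in S$ and $\nu_i$ is large. We abbreviate $\E=\E_i$, $\F=\F_i$, $\al=\al_i$ and $d=d_i$. The first adjunction has unit $\eta:\one\to\F\E$ and counit $\epsilon:\E\F\to\one$. The second has unit $\eta':\one\to\E\F$. Mates are taken with respect to the first adjunction unless stated otherwise. The mate of a crossing $T_{ij}$ means
$$(\F\E_j\epsilon)(\F T_{ij}\F)(\eta\E_j\F):\E_j\F\to\F\E_j.$$

\begin{Lemma}\label{lem:deg}
Let $A,B$ be short $\E$-words, where $A$ has target $\nu$, and let $0\le m,n\le2$.
\begin{enumerate}
\item[(a)] $\Hom(\F^mA,\F^nB)$ vanishes in degrees below $|m-n|\,d\nu_i-C$.
\item[(b)] If $A$ is $\one_\nu$ or a nonzero edge, then $\End(\F\F A)$ vanishes below degree $-2d$ and is one-dimensional in that degree.
\end{enumerate}
\end{Lemma}

\begin{proof}
By (ii), $\E^m\F^n$ is a sum of copies of $\F^{n-t}\E^{m-t}$, $0\le t\le\min(m,n)$, with shifts of absolute value at most $t\,d\nu_i+C$. Move $\F^m$ to the right hand side using $\eta'$, and then move $\F^{n-t}$ to the left hand side using $\eta$. This writes $\Hom(\F^mA,\F^nB)$ as a sum of shifts of the spaces $\Hom(\E^{n-t}A,\E^{m-t}B)$. These are bounded below by Lemma \ref{lem:est}, so the terms of index $t$ lie in degrees at least $(m+n-2t)d\nu_i-C$. This proves (a).

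For $m=n=2$ and $B=A$, only $t=2$ contributes in small degrees. Its contribution is $q_i^{2\nu_i-4}[2]_i[\nu_i]_i[\nu_i-1]_i\dim_q\End(A)$, which proves (b).
\end{proof}

Let $\tau$ span $\End^{-2d}(\F\F\one_\nu)$. By (iv) there is an $H$ of degree $2d$ with
\begin{equation}\label{eq:H}
\tau^2=0,\qquad \tau H+H\tau=1.
\end{equation}
The same holds for a nonzero crossing $T_{jj}$ at any weight. By one-dimensionality, the split inclusion $\sigma':\F\E\one_{\nu-\al}\to\E\F\one_{\nu-\al}$ can be scaled so that
\begin{equation}\label{eq:fork}
(\E\tau)(\eta'\F)=(\sigma'\F)(\F\eta').
\end{equation}
Similarly $\eta':\one_\nu\to\E\F\one_\nu$ is the inclusion of one extreme summand $\one_\nu$, and $\epsilon$ is the projection onto the other. Fix a retraction $r$ of $\eta'$. Its existence shows that $f\mapsto\F f$ is injective on 2-morphisms between words with target $\nu$.

\subsection{Generators}

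Call $\xi\in\End^{2d}(\F\one_\nu)$ a \emph{generator} if $\tau(\F\xi)\tau\ne0$. For its mate $y\in\End(\one_\nu\E)$, this means that $T_{ii}(y\E)T_{ii}\neq0$ for a nonzero crossing $T_{ii}$.

\begin{Lemma}\label{lem:gen}
\begin{enumerate}
\item[(a)] Generators exist. Let $\xi$ be one, with mate $y$.
\item[(b)] The maps $(\E\xi^n)\eta'$, $0\le n<\nu_i$, split off all summands $\one_\nu$ of $\E\F\one_\nu$. So do the maps $\epsilon(\E\xi^n)$. Moreover $\epsilon(\E\xi^{\nu_i-1})\eta'\neq0$.
\item[(c)] In small degrees, $\Hom(\F A,\F B)=\Hom(A,B)[\xi]$ for short $\E$-words with target $\nu$. If $A$ is short with source $\nu$, then $\End(A)[y]\to\End(A\E)$ is injective in small degrees. It is bijective in small degrees if $\E_i$ does not occur in $A$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Applying (ii) at $\nu-\al$ and then at $\nu$ gives
\begin{equation}\label{eq:EFF}
\E\F\F\one_\nu\cong\F\E\F\oplus\bigoplus_{[\nu_i-2]_i}\F\cong\F\F\E\oplus\bigoplus_{[\nu_i]_i}\F\oplus\bigoplus_{[\nu_i-2]_i}\F .
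\end{equation}

(a) We have $\End(\F\F)\cong\Hom(\F,\E\F\F)$. The summand $\F\F\E$ contributes nothing in small degrees, by Lemma \ref{lem:deg}. Every map $\one\to\E\F$ has the form $(\E f)\eta'$. So by \eqref{eq:fork}, $\End(\F\F)$ is spanned in small degrees by horizontal composites of two endomorphisms of $\F$ and by elements $(\F f)\tau(\F f')$.

Thus every element of degree zero has the form $p=c+\sum(\F f)\tau(\F f')$, with $c\in\kk$ and $\deg f+\deg f'=2d$. If there were no generator, then $\tau(\F f)\tau=0$ whenever $\deg f\le2d$, and so $p\tau=c\tau=\tau p$. This is false for $p=\tau H$.

(b) The Krull-Schmidt property holds, so a 2-morphism has a rank on the multiplicity space of any indecomposable 1-morphism (counting all shifts). By Lemma \ref{lem:deg}(a), $\F\F\E$ has no summand $\F$ and $\F\E$ has no summand $\one_\nu$. So $\F$ has multiplicity $2\nu_i-2$ in $\E\F\F$.

Write $\F\F$ as a sum of two shifts of some $G$. As $\xi$ is a generator, one matrix entry of $\F\xi$ is an isomorphism $G\to G$. Hence $\E\F\xi$ has rank at least $\nu_i-1$ on the multiplicity space of $\F$.

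The first decomposition in \eqref{eq:EFF} is compatible with $\xi$, and $\xi$ has rank zero on $\F$. So $\E\xi$ has rank at least $\nu_i-1$ on the $\nu_i$-dimensional multiplicity space of $\one_\nu$ in $\E\F$. It is therefore a single nilpotent Jordan block, and (b) follows.

(c) Use (b) to decompose $\Hom(\F A,\F B)\cong\Hom(A,\E\F B)$ and $\End(A\E)\cong\Hom(A\E\F,A)$. The summands $\one_\nu$ give the polynomials. The summand $\F\E$ gives $\Hom(\E A,\E B)$, respectively $\End(A\F)$, shifted up by $2d\nu_i$. The former is bounded below by Lemma \ref{lem:est}. If $\E_i$ does not occur in $A$, the latter is bounded below by (iii) and Lemma \ref{lem:deg}.
\end{proof}

\begin{Lemma}\label{lem:desc}
Let $A,B$ have target $\nu$ and let $g\in\Hom(\F A,\F B)$. If $\tau(\F g)=c\,(\F g)\tau$ for some $c\in\kk$, then $g=\F\bar g$ for a unique $\bar g\in\Hom(A,B)$.
\end{Lemma}

\begin{proof}
Apply $\E$ to the equation and precompose with $\eta'\F A$. By \eqref{eq:fork} we get
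$$(\sigma'\F B)(\F\eta'B)\,g=c\,(\sigma'\F B)\,\F\big((\E g)(\eta'A)\big).$$
Cancel the split inclusion $\sigma'$ and compose with $\F rB$.
\end{proof}

\subsection{Compression}

For each edge of colour $j$ near $\nu$, let $\sigma:\E_j\F\to\F\E_j$ be the isomorphism of (iii) or the projection of (ii), and choose a section $\sigma'$. Up to a nonzero scalar, $\sigma$ is the mate of any nonzero crossing $T_{ij}$.

For a short $\E$-word $A$ with target $\nu$, let $A^-$ be its translate by $-\al$. Composing the maps $\sigma$, and their sections, gives
$$\Sigma:A^-\F\to\F A,\qquad\Sigma':\F A\to A^-\F,\qquad\Sigma\Sigma'=1 .$$
The \emph{compression} of $f:A^-\F\to B^-\F$ is
$$\kappa(f)=\kappa_i(f)=\Sigma f\Sigma':\F A\to\F B .$$
Doing this twice gives $\kappa^2:\Hom(A^{--}\F\F,B^{--}\F\F)\to\Hom(\F\F A,\F\F B)$. Both can be computed one letter at a time, starting from the right.

\begin{Lemma}\label{lem:comp}
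We have $\kappa(1)=1$, and $\kappa(fg)=\kappa(f)\kappa(g)$ whenever $\deg(fg)$ is small. The same holds for $\kappa^2$. If $A\neq0$, then $\kappa^2(A^{--}\tau)$ is a nonzero multiple of $\tau A$.
\end{Lemma}

\begin{proof}
The complement of $\F A$ in $A^-\F$ is a sum of shifts of $\E$-words. So $\kappa(fg)-\kappa(f)\kappa(g)$ is a sum of maps factoring through $\E$-words. By Lemma \ref{lem:deg}(a), a nonzero such map has degree at least $2d\nu_i-C$. For $\kappa^2$ the complement is a sum of shifts of $\F^mB$, with $m<2$ and $B$ an $\E$-word, and the same argument applies.

For the last claim we may assume that $A$ is an edge. Then $\kappa^2(\tau)$ is a multiple of $\tau A$ by Lemma \ref{lem:deg}(b). It is nonzero, as we see by applying $\kappa^2$ to \eqref{eq:H}.
\end{proof}

Suppose now that we are given the data of a twisted action near $\nu$, and that each $\sigma$ is the mate of $T_{ij}$. Let $\com^k_\nu\in\End(\F\one_\nu)$ be the mate of $\om^k$ on the edge $\one_\nu\E$. By Lemma \ref{lem:gen}(c), $\com^k_\nu$ commutes with all maps $\F A\to\F B$ of small degree. For a word $A$ from $\la$ to $\nu$ with colours $j_1,j_2,\dots$, consider the equations
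\begin{gather}
\kappa(\om^k_{A^-}-\com^k_\la)=\om^k_A-\com^k_\nu,\tag{D1}\\
\kappa(x_r^-)=x_r-\com^{j_r}_\nu,\tag{D2}\\
\kappa(T_r^-)=T_r,\tag{D3}\\
Q^{\nu-\al}_{jk}(u,v)=Q^\nu_{jk}(u+\com^j_\nu,v+\com^k_\nu).\tag{D4}
\end{gather}
Here $x_r^-$ and $T_r^-$ are the operators on $A^-$. Computing one letter at a time shows that (D1) and (D2) for edges imply (D1) and (D2) for all short words. Likewise (D3) reduces to words of two letters.

\begin{Lemma}\label{lem:D}
Condition (T2) implies (D1). Conditions (T2) and (K1) imply (D2). Relation (K3) implies (D3). Finally, (D4) is equivalent to (T3) for the edge $\one_\nu\E$.
\end{Lemma}

\begin{proof}
Let $e$ be an edge of colour $j$ from $\la$ to $\nu$. The mates of (T2) and of $x_1T_{ij}-T_{ij}x_2=\delta_{ij}$ are
$$\sigma(\om^k_{e^-}-\com^k_\la)=(\om^k_e-\com^k_\nu)\sigma,\qquad (y_e-\com^j_\nu)\sigma-\sigma y_{e^-}=\delta_{ij}\eta\epsilon.$$
Compose with $\sigma'$. Since $\epsilon\sigma'=0$ by Lemma \ref{lem:deg}(a), we get (D1) and (D2).

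On $\E_i\E_j\E_k$, the mates of $T_1T_2T_1$ and $T_2T_1T_2$ are
\begin{equation}\label{eq:mates}
(\F T_{jk})\Sigma\qquad\text{and}\qquad\Sigma(T_{jk}^-\F).
\end{equation}
The mate of the right hand side of (K3) factors through an $\E$-word. By Lemma \ref{lem:deg}(a) it vanishes after composing with $\Sigma'$, which gives (D3). The last claim is immediate.
\end{proof}

\section{Step \#1 -- The action near a very dominant weight}

Put $\gamma_0=\sum_i\al_i$.

\begin{Proposition}\label{prop:seed}
There is a constant $M_0$ such that, if $\mu\in S$ has all coordinates at least $M_0$, then there is a twisted action on the box $[\mu-5\gamma_0,\mu]$.
\end{Proposition}

The proof takes up this section. We work in a box $[\mu-h\gamma_0,\mu]$ with $h$ a sufficiently big constant, and discard a few bottom layers whenever an identity involves lower weights. If $M_0$ is big enough, all weights of this box lie in $S$ and have only large coordinates, and all $\E$-words in it are nonzero.

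Choose nonzero crossings $T_{ij}$ and let the maps $\sigma$ be their mates. Choose generators $\xi_i^\nu\in\End(\F_i\one_\nu)$. For $e=\one_\nu\E_j$ let $y_e$ be the mate of $\xi^\nu_j$. On a word of two letters we write $y_1,y_2$ for these elements.

\subsection{Definition of $\om$}

Let $e$ be an edge of any colour $j$ from $\la$ to $\nu$. By Lemma \ref{lem:gen}(c),
\begin{equation}\label{eq:om}
\kappa_i(\xi_i^\la)=c^i_e\,\xi^\nu_i-\om^i_e
\end{equation}
for unique $c^i_e\in\kk$ and $\om^i_e\in\End^{2d_i}(e)$. Since $\tau\xi_i^\la\tau$ is a nonzero multiple of $\tau$, Lemma \ref{lem:comp} shows that its image under $\kappa_i^2$ is nonzero. As $\om^i_e$ commutes with $\tau$, this forces $c^i_e\neq0$.

If $j\ne i$ then $\sigma$ is invertible, and the mate of \eqref{eq:om} is
\begin{equation}\label{eq:slide}
c^i_e\,T_{ij}\,y_1=(y_2+\om^i_e)\,T_{ij}.
\end{equation}

\begin{Lemma}\label{lem:lead}
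For $j\neq i$, the element $T_{ij}T_{ji}\in\End(\E_j\E_i)$ is a polynomial in $y_2$ over $\End(\E_j)$ of degree $-a_{ij}$, and its leading coefficient is a nonzero scalar.
\end{Lemma}

\begin{proof}
It is a polynomial of degree at most $-a_{ij}$ by Lemma \ref{lem:gen}(c), and the coefficient of $y_2^{-a_{ij}}$ has degree zero. Let $\E_j$ go from $\la$ to $\nu$, so that $\la_i=\nu_i-a_{ij}$. Define a map $\End(\E_j\E_i)\to\End(\E_j)$ by $\tr(f)=(\E_j\epsilon)(f\F_i)(\E_j\eta')$.

We have $(\E_j\epsilon)(T_{ij}\F_i)=(\epsilon\E_j)(\E_i\sigma)$. By one-dimensionality, $(T_{ji}\F_i)(\E_j\eta')$ is a nonzero multiple of $(\E_i\sigma^{-1})(\eta'\E_j)$. So for $n=\nu_i-1$, the element $\tr(T_{ij}y_1^nT_{ji})$ is a nonzero multiple of $\epsilon(\E_i(\xi_i^\nu)^n)\eta'$. It is nonzero by Lemma \ref{lem:gen}(b).

By \eqref{eq:slide}, $\tr\big((y_2+\om^i_e)^nT_{ij}T_{ji}\big)\neq0$. On the other hand $\tr(y_2^m)=0$ for $m<\la_i-1=n-a_{ij}$, since it has negative degree. The claim follows.
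\end{proof}

\begin{Lemma}\label{lem:c}
For all $i,j,k$ we have $\kappa_i(T^-_{jk})=c_{ijk}T_{jk}$ for a scalar $c_{ijk}\neq0$, which may depend on the weight.
\end{Lemma}

\begin{proof}
By Lemma \ref{lem:gen}(c), $\kappa_i(T_{jk}^-)$ is a multiple of $T_{jk}$. If $j=k$ it is nonzero by \eqref{eq:H} and Lemma \ref{lem:comp}.

Next let $e$ be an edge of colour $k$. By Lemma \ref{lem:gen}(c), $\kappa_i(y_{e^-})=c\,y_e+f$ with $c\in\kk$ and $f\in\End(\F_i)$. Compressing $T^-_{kk}y^-_1T^-_{kk}$, which is a nonzero multiple of $T^-_{kk}$, shows that $c\ne0$.

Now let $j\neq k$. In small degrees $\End(\F_i\E_j\E_k)=\End(\F_i\E_j)[y_2]$. The map $\kappa_i$ takes $\End(\E_j^-)$ into $\End(\F_i\E_j)$, and it takes $y_2^-$ into $c\,y_2+\End(\F_i\E_j)$. By Lemma \ref{lem:lead} it does not kill $T^-_{kj}T^-_{jk}$, so it does not kill $T^-_{jk}$.
\end{proof}

The element $\xi_i^\la$ commutes with $T^-_{jk}$. Compress this identity and compare coefficients of $\xi_i^\nu$. We find that the product of the $c^i_e$ along $\E_j\E_k$ equals the product along $\E_k\E_j$. A box is simply connected, so we can rescale the $\xi_i^\nu$ to make every $c^i_e$ equal to $1$. Comparing constant terms in the same identity now gives (T2). Condition (T1) holds because $\End(\one_\nu\E_j)=Z_\nu[y_e]$ in small degrees.

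\subsection{The relation (K1)}

Let $j\ne i$. Equation \eqref{eq:slide} now says that $T_{ij}x_1=x_2T_{ij}$. In small degrees,
$$\Hom(\E_i\E_j,\E_j\E_i)\cong\End(\F_i\E_j)\sigma=\End(\E_j)[\xi_i]\,\sigma .$$
So this space is freely generated by $T_{ij}$ over $\End(\E_j\E_i)=Z_\nu[x_1,x_2]$.

Put $f=x_1T_{ij}-T_{ij}x_2$. Since $T_{ji}x_1=x_2T_{ji}$ and $T_{ji}T_{ij}$ is a polynomial, we have $T_{ji}f=0$. Hence $T_{ij}T_{ji}f=0$, and $f=0$ by Lemma \ref{lem:lead}.

Now let $j=i$ and $T=T_{ii}$. By \eqref{eq:om}, the map $\sigma\xi_i^\la-(\xi_i^\nu-\om^i_e)\sigma:\E_i\F_i\one_\la\to\F_i\E_i\one_\la$ vanishes on the image of $\sigma'$. It therefore factors through copies of $\one_\la$. Its degree is $2d_i=\deg\eta+\deg\epsilon$, so it is a multiple of $\eta\epsilon$.

Taking mates, $Tx_1-x_2T$ is a scalar. This scalar is nonzero because $Tx_1T\neq0$. Rescale $T$ so that
$$Tx_1-x_2T=1.$$
Then $Tx_1T=T=-Tx_2T$, and $Tx_1x_2T=Tx_1(Tx_1-1)=0$.

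Put $f=x_1T-Tx_2-1$. The identities above give $Tf=0$ and $Tx_2f=0$. Also
$$T(x_1+x_2)=T(x_1+x_2)(Tx_1-x_2T)=-T(x_1+x_2)x_2T,$$
so $T(x_1+x_2)f=0$. Hence $f=(Tx_1-x_2T)f=0$. This proves (K1), and (D2) follows from Lemma \ref{lem:D}.

\subsection{The relation (K2)}

We have $T_{ii}^2=0$ for degree reasons. For $j\neq k$, define $Q^\nu_{jk}$ by $T_{kj}T_{jk}=Q^\nu_{jk}(x_1,x_2)$ on $\one_\nu\E_j\E_k$. Computing $T_{jk}T_{kj}T_{jk}$ in two ways gives $Q_{jk}^\nu(u,v)=Q^\nu_{kj}(v,u)$. By Lemma \ref{lem:lead} these polynomials are parameters.

Order $I$. For $j<k$, rescale $T_{kj}$ so that the coefficient of $u^{-a_{jk}}$ in $Q^\nu_{jk}$ is $1$. Compressing (K2) in the direction $i$ gives
$$Q^{\nu-\al_i}_{jk}(x_1-\com^j_\nu,x_2-\com^k_\nu)=c_{ijk}c_{ikj}\,Q^\nu_{jk}(x_1,x_2)$$
in the polynomial ring $\End(\F_i\one_\nu)[x_1,x_2]$. Comparing leading coefficients,
\begin{equation}\label{eq:cc}
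c_{ijk}c_{ikj}=1\qquad(j\ne k).
\end{equation}
Thus (D4) holds for every $i$, which is (T3).

\subsection{The relation (K3)}

On $\E_i\E_j\E_k$ write $B_{ijk}=T_1T_2T_1$ and $B'_{ijk}=T_2T_1T_2$. By \eqref{eq:mates}, $B_{ijk}\ne0$, and the mate of $B'_{ijk}-c_{ijk}B_{ijk}$ vanishes on the image of $\Sigma'$.

If $i\notin\{j,k\}$ then $\Sigma$ is invertible. If $i=j$ then $B_{ijk}$ and $B'_{ijk}$ are proportional by Lemma \ref{lem:est}. In both cases $B'_{ijk}=c_{ijk}B_{ijk}$.

If $i=k\neq j$, the mate factors through maps $\E_j\E_i\F_i\to\E_j$ of the form $\E_j(\epsilon(f\F_i))$. So $B'_{iji}=c_{iji}B_{iji}-p$, where $p$ is a sum of horizontal composites of elements of $\End(\E_i\E_j)$ and $\End(\E_i)$. Such a $p$ lies in the polynomial ring $Z_\nu[x_1,x_2,x_3]$.

\emph{Distinct colours.} Let $i,j,k$ be distinct, and put $\Psi=T_1T_2$ on $\E_i\E_j\E_k$. By (K1) and (K2),
$$B_{jik}T_1=\Psi\,Q_{ij}(x_1,x_2),\qquad B'_{jik}T_1=T_2B_{ijk}=c_{ijk}^{-1}\,\Psi\,Q_{ij}(x_1,x_2).$$
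The element $\Psi\,Q_{ij}(x_1,x_2)$ is nonzero, since composing it with the reverse crossings gives a product of $Q$'s. So $c_{ijk}c_{jik}=1$. Together with \eqref{eq:cc}, this reduces us to arranging that $c_{ijk}=1$ for $i<j<k$.

These scalars form a 3-cochain on the cubical complex of the box. For $i<j<k<l$, applying $\kappa_i$ to $B'_{jkl}=c_{jkl}B_{jkl}$ gives exactly the cocycle condition on a 4-cube. Rescaling the $T_{ij}$ with $i<j$, and the $T_{ji}$ by the inverse scalars, multiplies the cocycle by an arbitrary coboundary. It does not affect the relations proved so far. The box is contractible, so we can make the cocycle trivial.

\emph{Repeated colours.} Compressing (K1) shows that $c_{ijj}=1$ for all $i,j$. For $j\neq i$, relations (K1) and (K2) give
$$B_{iji}x_1-x_3B_{iji}=Q_{ij}(x_1,x_2),\qquad B'_{iji}x_1-x_3B'_{iji}=Q_{ij}(x_3,x_2).$$
Hence $c_{iji}Q_{ij}(x_1,x_2)-Q_{ij}(x_3,x_2)=(x_1-x_3)p$. Setting $x_1=x_3$ gives $c_{iji}=1$, and then $p$ is the right hand side of (K3). Finally $c_{iij}=1$ by \eqref{eq:cc}. This proves Proposition \ref{prop:seed}.

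\section{Step \#2 -- Adding a layer}

\begin{Proposition}\label{prop:layer}
Let $\cB=[\mu',\mu]$ be a box with $\mu-\mu'\ge5\gamma_0$, and suppose that $\mu_i$ is large. Then a twisted action on $\cB$ extends to $[\mu',\mu+\al_i]$. An untwisted action extends to an untwisted action.
\end{Proposition}

\begin{proof}
We use the abbreviations of Step \#0. Call a weight \emph{new} if it lies in the added layer, and call an $\E$-word new if its target is new. A new weight $\nu$ differs from $\mu+\al$ by simple roots other than $\al$, so $\nu_i\ge\mu_i+2$ is large. Data at weights outside $S$ are zero. We shall define the new data by equations (D1)--(D4).

\emph{The maps $\sigma$.} Consider the top three layers of $\cB$. There (K1) shows that $T_{ii}$ is nonzero on nonzero words, and that the mates of the $y_e$ of colour $i$ are generators. If $j\ne i$ and $\E_j\neq0$, then $T_{ij}T_{ji}=Q_{ji}(x_1,x_2)$ is nonzero by Lemma \ref{lem:gen}(c). So for edges in these layers we may take $\sigma$ to be the mate of $T_{ij}$. By Lemma \ref{lem:D}, equations (D1)--(D4) then hold there. For new edges choose $\sigma$ arbitrarily.

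\emph{The elements $\om$ on new edges of colour $i$.} Let $e=\one_\nu\E$ be new and drop the superscript $k$. Put $g=\kappa(\om_{e^-}-\com_{\nu-\al})\in\End(\F\one_\nu\E)$. By (T2), the endomorphism $\om_{e^{--}}-\com_{\nu-2\al}-\com_{\nu-\al}$ of $e^{--}\F\F$ commutes with $\tau$. By (D1) its image under $\kappa^2$ is $\F g-\com_{\nu-\al}$. This image commutes with $\tau$ by Lemma \ref{lem:comp}.

For a word $W$ with source $\nu$, define $\rho:\End(W\E)\to\End(W)$ by $\rho(f)=(Wr)(f\F)(W\eta')$. This is a map of $\End(W)$-bimodules with $\rho(1)=1$, and it commutes with adding letters on the left. So $\F\rho(g)-\com_{\nu-\al}$ commutes with $\tau$.

Define $\om_e$ by $\com_\nu=-\rho(g)$. Then
\begin{equation}\label{eq:flat}
\com_{\nu-\al}+\com_\nu\ \text{ commutes with $\tau$ on }\F\F\one_\nu .
\end{equation}
Taking mates as in Lemma \ref{lem:D}, we obtain (D1) for $e$.

\emph{The remaining data.} Let $\nu$ be new. Consider the following 2-morphisms, in which $e$ is a new edge of colour $j$ from $\la$ to $\nu$:
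\begin{gather*}
\kappa(\om^k_{e^-}-\com^k_\la)+\com^k_\nu\quad(j\neq i),\qquad\kappa(y_{e^-})+\com^j_\nu,\\
\kappa(T^-_{kl}),\qquad Q^{\nu-\al}_{kl}(u-\com^k_\nu,v-\com^l_\nu).
\end{gather*}
Put $s^k_\nu=\com^k_{\nu-\al}+\com^k_\nu$. Apply $\F$ to these 2-morphisms and use (D1)--(D4) one layer lower. We obtain
\begin{gather*}
\kappa^2(\om^k_{e^{--}}-s^k_\la)+s^k_\nu,\qquad\kappa^2(y_{e^{--}})+s^j_\nu,\\
\kappa^2(T^{--}_{kl}),\qquad Q^{\nu-2\al}_{kl}(u-s^k_\nu,v-s^l_\nu).
\end{gather*}
By \eqref{eq:flat} and Lemma \ref{lem:comp}, each of these commutes with $\tau$, the third one up to a scalar. By Lemma \ref{lem:desc}, the original four are therefore of the form $\F\om^k_e$, $\F y_e$, $\F T_{kl}$ and $\F Q^\nu_{kl}$. This defines the new data, and (D1)--(D4) hold for all new words of at most three letters. The $Q^\nu$ are parameters, since translation preserves leading coefficients.

\emph{The relations.} It suffices to check each relation after applying $\F$. Recall that $\kappa$ is multiplicative and that the $\com^k_\nu$ commute with everything in small degrees.

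Conditions (T1) and (T2) on a new word $A$ follow from those on $A^-$ by (D1)--(D3). By (D2) and (D3), compressing (K1)--(K3) on $A^-$ gives the same relations for the operators $x_r-\com_\nu^{j_r}$ and $T_r$, with parameters $Q^{\nu-\al}$. By (D4) these are equivalent to (T4) on $A$.

For new edges of colour $i$, (T3) is (D4). For another new edge $e$ from $\la$ to $\nu$, we have on $e^-\F$
$$Q_{kl}^\la(u,v)=Q_{kl}^{\nu-\al}(u+\om^k_{e^-}-\com^k_\la,\ v+\om^l_{e^-}-\com^l_\la).$$
Compressing this and using (D1) and (D4) gives (T3) for $e$.

Finally, if $\om=0$ on $\cB$, the formulas above give $\om=0$ on the new edges.
\end{proof}

\section{Step \#3 -- Reaching all weights}\label{sec:all}

We now prove Theorem \ref{thm:main}(a). Since the Cartan matrix is indecomposable and not of finite type, there is $\beta_0=\sum n_i\al_i$ with all $n_i$ positive integers and $(\beta_0,\al_i)\le0$ for all $i$ \cite[Theorem 4.3]{Kac}.

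Choose $M\geq M_0+2$ such that any coordinate $\ge M-2$ is large, and put $N=M\sum n_id_i$. If $\sum\La_i\ge N$ and $\nu\le\La$, then
$$\sum n_id_i\nu_i=(\nu,\beta_0)\ge(\La,\beta_0)\ge N.$$
So every $\nu\le\La$ has a coordinate which is at least $M$.

Define weights $\mu^0=\La,\mu^1,\mu^2,\dots$ of $S$ as follows. Pass from $\mu^m$ to $\mu^{m+1}=\mu^m-\al_i$, where $i$ is a colour with $\mu^m_i\ge M$. A coordinate which is at least $M$ stays so until its colour is used. We may therefore arrange that such a colour is always used eventually.

If a colour is used infinitely often, then so are its neighbours in the Dynkin diagram, as otherwise their coordinates would grow without bound. So every colour is used infinitely often. Once a colour has been used, its coordinate stays at least $M-2$. Hence for $m\gg0$ all coordinates of $\mu^m$ are at least $M_0$.

For such $m$, Proposition \ref{prop:seed} gives a twisted action on $[\mu^m-5\gamma_0,\mu^m]$. Proposition \ref{prop:layer} raises the top corner successively to $\mu^{m-1},\dots,\mu^0=\La$. Every finite subset of $S$ lies in $[\mu^m-5\gamma_0,\La]$ for $m\gg0$.

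A twisted action on all weights is a solution of a countable system of polynomial equations in countably many unknowns over $\kk$. (We include among the unknowns the inverses of the leading coefficients of the $Q^\nu$.) We have shown that every finite subsystem has a solution, so the equations lie in a maximal ideal. Its residue field has countable dimension over the uncountable algebraically closed field $\kk$, and so equals $\kk$. This proves Theorem \ref{thm:main}(a). It is the only place where the assumptions on $\kk$ are used.

\section{Step \#4 -- Removing the twist}

We prove Theorem \ref{thm:main}(b). By Proposition \ref{prop:layer} and the argument of Step \#3, it is enough to untwist the action of Proposition \ref{prop:seed}.

Given elements $\zeta^\nu_k\in Z^2_\nu$, we obtain another twisted action as follows. On an edge $e$ of colour $j$ from $\la$ to $\nu$, replace $y_e$ by $y_e+\zeta_j^\nu$ and $\om^k_e$ by $\om^k_e+\zeta^\nu_k-\zeta^\la_k$. Replace $Q^\nu_{jk}(u,v)$ by $Q^\nu_{jk}(u-\zeta_j^\nu,v-\zeta^\nu_k)$.

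So we fix $k$, drop it from the notation, and look for elements $\zeta^\nu$ with $\zeta^\nu=\zeta^\la-\om_e$ on every edge of the box. Recall that $\End^2(e)=Z^2_\nu\oplus\kk y_e$.

Let $\mu'$ be the bottom corner of the box. On the edge $e=\E_j\one_{\mu'}$, the class $\theta_i\in Z_{\mu'}$ has a nonzero $y_e$-coefficient exactly when $i=j$. So we can choose $\zeta^{\mu'}$ such that $\zeta^{\mu'}-\om_e\in Z_{\mu'+\al_j}$ for all these edges.

We continue by induction on the height of $\nu$. For an edge $e$ of colour $j$ from $\la$ to $\nu$ in the box, write
$$w_e:=\zeta^\la-\om_e=\zeta_e+c_ey_e,\qquad \zeta_e\in Z_\nu^2,\ c_e\in\kk.$$
We must show that $c_e=0$ and that $\zeta_e$ does not depend on $e$.

Suppose that a second edge $\bar e$, of colour $l\ne j$, ends at $\nu$. Then $T_{jl}w_e=w_{\bar e}T_{jl}$ by (T2) and induction. By (K1) this reads $(\zeta_e+c_ex_2)T_{jl}=(\zeta_{\bar e}+c_{\bar e}x_1)T_{jl}$. Since $T_{jl}$ is a free generator over $Z_\nu[x_1,x_2]$, we get $c_e=c_{\bar e}=0$ and $\zeta_e=\zeta_{\bar e}$.

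Otherwise $\nu=\mu'+n\al_j$. The case $n=1$ holds by the choice of $\zeta^{\mu'}$. If $n\ge2$, then $w_e$ commutes with $T_{jj}$ by (T2), so $0=T_{jj}w_eT_{jj}=c_eT_{jj}$. This completes the proof.

\section{Applications}

\subsection{Uniqueness of categorifications}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
By Lemma \ref{lem:pos}, Theorem \ref{thm:main}(a) applies to $\K_\cA$. Since $Z_\La=\kk$, the parameters $Q=Q^\La$ have scalar coefficients.

For $\bj=(j_1,\dots,j_n)$ put $\F_\bj=\F_{j_n}\cdots\F_{j_1}$. Take mates of the action on the words $\one_\La\E_{j_1}\cdots\E_{j_n}$ and evaluate at $L$. The adjunction shifts add up to a number depending only on $\beta=\sum\al_{j_r}$. So we get graded homomorphisms
$$\phi_\beta:R_Q(\beta)^{\rm op}\to\End\Big(\bigoplus_\bj\F_\bj L\Big).$$
They intertwine adding a strand of colour $i$ with applying $\F_i$.

By (i) and (ii), $\End(\F_iL)$ vanishes in degrees $\ge2d_i\La_i$. Hence $\phi_\beta$ factors through $R^\La_Q(\beta)$. The dimension of the target of $\phi_\beta$ is determined by (i)--(iii), so it equals $\dim R^\La_Q(\beta)$ by (F1). It remains to show that the kernel $K(\beta)\subset R^\La_Q(\beta)$ is zero.

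Induction is exact, so it takes the left module $K(\beta)$ to a submodule of $K(\beta+\al_i)$. Suppose that $K(\beta)\ne0$. Then its class in $V(\La)$ is nonzero.

The module $V(\La)$ is generated under the $E_i$ by its extremal weight vectors, because the subspace they generate is stable under the $F_i$. Its contravariant form is nondegenerate. So some monomial in the $F_i$ takes the class of $K(\beta)$ to a nonzero vector of an extremal weight $w\La$. Hence $K(\La-w\La)\neq0$.

But $R^\La_Q(\La-w\La)$ is a simple algebra. Indeed, its Grothendieck group has rank one, and the projective module obtained by applying maximal divided powers along a reduced word for $w$ has endomorphism ring $\kk$. So $\phi_{\La-w\La}=0$, which contradicts $\cA_{w\La}\neq0$.

Thus each $\phi_\beta$ is an isomorphism. The objects $\F_\bj L$ generate $\cA$ under sums, shifts and summands, so we obtain an equivalence commuting with the $\F_i$. By adjunction it commutes with the $\E_i$.
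\end{proof}

\subsection{Trees}

\begin{proof}[Proof of Corollary \ref{cor:tree}]
Take the untwisted action of Theorem \ref{thm:main}(b). By (ii), an edge is nonzero as soon as both of its ends lie in $S$. So the degree zero coefficients of $Q^\nu$ do not depend on $\nu$.

For adjacent $i,j$ we have $Q_{ij}=t_{ij}u+t_{ji}v+c_{ij}$, where $t_{ij},t_{ji}\in\kk^\times$ and $c_{ij}$ lies in the centre of $\K$. Choose a root of the tree. Moving away from it, translate the dots of each colour by a central element so as to cancel each $c_{ij}$.

We obtain a quiver Hecke action with scalar parameters. Together with (i)--(iii) and the conditions defining type $\La$, this is a $Q$-strong 2-representation in the sense of \cite{CL}. By \cite[Theorem 1.1]{CL} it extends to a 2-representation of $\dot{\mathcal U}_Q(\g)$.
\end{proof}

\section{The divided square}\label{sec:fold}

Condition (iv) is not a formal consequence of the other conditions, as the following example for $\mathfrak{sl}_2$ over $\mathbb C$ shows.

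Start with the usual categorification of $V(4)$ by bimodules over the cohomology rings of the Grassmannians of $\mathbb C^4$. Keep the part with weights $\la\geq0$, and define the negative part to be its mirror image. That is, for $\la\ge0$ give the weight $-\la$ the same ring as $\la$, and set
$$\F\one_{-\la}:=\E\one_\la,\qquad\E\one_{-\la-2}:=\F\one_{\la+2}.$$
Conditions (i) and (ii) are invariant under this reflection, and at weight zero $\E\F\one_0=\F\E\one_0$ tautologically. The centres are cohomology rings. With $\theta$ the first Chern class, all the axioms of \cite[\S2.2]{Ca} hold.

However, the new $\E\E\one_{-2}$ is the old $\E\F\one_2$, which equals
$$\big(H^*(\mathbb P^3)\otimes H^*(\mathbb P^3)\big)\oplus\one_2\langle1\rangle\oplus\one_2\langle-1\rangle$$
up to a shift of the first summand. That summand is indecomposable and occurs only once. So (iv) fails and there is no nilHecke action.

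Some hypothesis such as (iv) must therefore be added to \cite[Theorem 2.2]{Ca}, in its version of September 2014. It is present in the alternative definition of \cite[\S13]{Ca}.

\appendix
\section{Spaces of morphisms}

The results here use only (i)--(iii), (F1) and (F2). They hold for every dominant $\La$.

\begin{Lemma}\label{lem:trace}
Let $\K$ satisfy (i)--(iii), with finite dimensional spaces $\Hom^d$ and with each $Z_\nu$ bounded below. Suppose its nonzero objects are indexed by $S(\La')$, for a dominant $\La'\le\La$.
\begin{enumerate}
\item[(a)] We have $z_{w\nu}=z_\nu$ for all $w$ in the Weyl group.
\item[(b)] For $\E$-words $A,B$ we have $\dim_q\Hom(A,B)=\sum_\nu p_\nu z_\nu$. Here $\nu$ runs over the dominant weights $\le\La$. The $p_\nu$ are Laurent polynomials, almost all zero, which depend only on $A$, $B$ and $\La$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For a word $W$ from $\la$ to $\la$, put
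$$h(W)=q^{(\la,\la)-(\La,\La)}\dim_q\Hom(\one_\la,W).$$
By (ii) and (iii), $h$ respects the commutation relations of $U_q(\g)$. By (i) and the identity $(\la+\al_i,\la+\al_i)-(\la,\la)=2d_i(\la_i+1)$, it is unchanged when the first letter of $W$ is moved to the end.

Modulo shorter words we can put the $\F$'s of $W$ on the left. Moving the first $\F_i$ to the end then gives a word based at $\la+\al_i$. Weights are bounded above by $\La$, so this process stops. It expresses $h(W)$ as a finite combination of the $z_\nu$, $\nu\le\La$, whose coefficients are Laurent polynomials depending only on $W$ and $\La$. In particular $h(W)$ is a Laurent series.

Restricted to one $\al_i$-string, $h$ is a trace on the quotient of $\dot U_q(\mathfrak{sl}_2)$ by the idempotents of weights outside $S(\La')$. This quotient is split semisimple over $\mathbb Q(q)$. The idempotents $1_\nu$ and $1_{s_i\nu}$ have equal rank on each of its simple modules. So $h(\one_\nu)=h(\one_{s_i\nu})$, which proves (a).

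By adjunction, $\dim_q\Hom(A,B)$ is a power of $q$ times some $h(W)$. Grouping terms by means of (a) gives (b).
\end{proof}

\begin{Lemma}\label{lem:est}
Let $\K$ have type $\La$, and let $A,B$ be $\E$-words with the same source and target. Let $R_{A,B}$ be the corresponding block of a quiver Hecke algebra over $\kk$, and let $m$ be its lowest degree. Then $\Hom^d(A,B)=0$ for $d<m$, and $\dim\Hom^m(A,B)\le\dim R^m_{A,B}$.
\end{Lemma}

\begin{proof}
For a dominant $\La'\le\La$, let $\mathcal U^{\La'}$ be the quotient of the Khovanov-Lauda 2-category by the ideal generated by the $\one_\nu$ with $\nu\notin S(\La')$. By (F1), its objects in $S(\La')$ are nonzero. By (F2), their centres have graded dimension in $1+q\mathbb N[[q]]$, and the present lemma holds in $\mathcal U^{\La'}$.

Take $p_\nu$ as in Lemma \ref{lem:trace}, and let $q^d$ be the lowest power occurring in any of them. Let $\La'$ be minimal among the $\nu$ for which it occurs. Then $q^d$ occurs in $\dim_q\Hom(A,B)$ computed in $\mathcal U^{\La'}$, so $d\ge m$. This gives the vanishing in $\K$.

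It also shows that $\dim\Hom^m(A,B)$ is the sum of the coefficients of $q^m$ in the $p_\nu$ with $\nu\in S(\La)$. This number is the same for $\K$ and for $\mathcal U^\La$.
\end{proof}

\begin{Lemma}\label{lem:pos}
If $\cA$ is a naive categorification of $V(\La)$, then $\K_\cA$ has type $\La$.
\end{Lemma}

For cyclotomic quiver Hecke algebras, the grading of the centre and the question of its degree zero part are studied in \cite{SVV}. We need an argument that uses no Hecke action.

\begin{proof}
By (ii) and (iii), the objects $\F_\bj L$ generate $\cA$ under sums, shifts and summands. The graded dimensions of the spaces of morphisms between them are determined by (i)--(iii), so they agree with those in (F1). In particular they are finite, and $\F_\bj L\ne0$ exactly when the corresponding monomial is nonzero in $V(\La)$.

Hence the nonzero objects of $\K_\cA$ are indexed by $S(\La)$, and its spaces of 2-morphisms are finite dimensional. By Lemma \ref{lem:trace}(a), it remains to show that $z_\la\in1+q\mathbb N[q]$ for dominant $\la\in S(\La)$.

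This is clear for $\la=\La$. Let $\la<\La$. By descending induction and Lemma \ref{lem:trace}(a), we may assume the claim for all $\nu>\la$ in $S(\La)$. For $\nu_i\ge1$, conditions (i) and (ii) give
$$\dim_q\End(\one_\nu\E_i)=(1+q_i^2+\dots+q_i^{2\nu_i-2})\,z_\nu+q_i^{2\nu_i}\dim_q\End(\E_i\one_\nu).$$
Iterating, we see that for $\nu>\la$ with $\nu_i\ge1$, the only endomorphisms of $\one_\nu\E_i$ of degree $\le0$ are the scalars. This applies to each edge $\E_j\one_\la$. So an element of $Z_\la$ of negative degree vanishes on the image of every $\F_j$, and is therefore zero.

Now let $\zeta_\la\in Z^0_\la$. By induction on height, we construct scalars $\zeta_\nu$ for $\nu>\la$ such that $\zeta$ slides across every edge with source $\geq\la$. Put $\gamma=\nu-\la$ and let $J$ be its support.

Suppose that $\nu_i\ge1$ for some $i\in J$. Let $\zeta_\nu$ be the scalar by which $\zeta_{\nu-\al_i}$ acts on $\one_\nu\E_i$. For $j\in J\setminus\{i\}$, induction and the isomorphism $\F_i\one_\nu\E_j\cong\E_j\F_i$ show that $\zeta_\nu-\zeta_{\nu-\al_j}$ vanishes on $\F_i\one_\nu\E_j$. As $\one_\nu$ is a summand of $\E_i\F_i\one_\nu$, it vanishes on $\one_\nu\E_j$.

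Otherwise $\nu_j\le0$ for all $j\in J$. Then $(\nu,\gamma)\le0$, and $(\gamma,\al_j)\le0$ for $j\in J$ because $\la$ is dominant. Decompose $V(\La)$ into simple modules for the Levi subalgebra of $J$. If a summand with highest weight $\mu$ has $\nu$ as a weight, then $0\ge(\nu,\gamma)\ge(\mu,\gamma)\ge0$. So $\mu_j=0$ for all $j\in J$, and the summand is trivial. Hence $\F_j\one_\nu=0$ for all $j\in J$. There is no condition on $\zeta_\nu$, and we set it to zero.

It follows that $\zeta_\la$ acts on every $\F_\bj L$ of weight $\la$ by the same scalar $\zeta_\La$. So $Z^0_\la=\kk$.
\end{proof}

\end{document}
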